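\documentclass[11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,epigraph}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{assum}[thm]{Standing Assumption}
\newcommand{\F}{\mathcal F}
\newcommand{\Sy}{\mathcal S}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\inte}{int}

\title{Ribbons, drains, and $C^1$ approximations of taut foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
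\maketitle

\begin{abstract}
We show that every cooriented $C^0$-foliation without invariant transverse measure on a closed oriented $3$-manifold can be approximated by foliations with $C^1$ tangent plane fields. It follows that a rational homology sphere or a hyperbolic $3$-manifold which carries a cooriented taut foliation carries one of class $C^1$. It also follows that a surface group action on the circle with no invariant measure is a limit of $C^1$ actions. The proof builds on the ribbons and drains with which Massoni and Zung control contact approximations. We use ribbons to collect all the curvature of a smooth approximating plane field in a few places, and we construct a drain which disposes of it exactly, with $C^1$ regularity.
\end{abstract}

{\small\tableofcontents}

\epigraph{All the rivers run into the sea; yet the sea is not full; unto the place from whence the rivers come, thither they return again.}{---\emph{Ecclesiastes} 1:7}

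\section{Introduction}

\subsection{Motivation}

A cooriented foliation of a closed $3$-manifold is \textbf{taut} if each leaf meets a closed transversal. It is a \textbf{$C^0$-foliation} if its leaves are $C^1$ and its tangent plane field is continuous. Many of the known taut foliations have no further regularity. This is the case for those built from branched surfaces \cite{Li02,LR14}, by gluing along tori \cite{BGH}, or from pairs of contact structures \cite{Mas24,MZ}. These constructions split leaves apart and fill the gaps. The holonomy they produce is merely continuous, and the tangent plane field need not even determine the foliation.

\begin{question}\label{q:main}
Can a taut $C^0$-foliation be approximated by $C^1$ foliations? If a manifold carries a taut $C^0$-foliation, does it at least carry a taut $C^1$ foliation?
\end{question}

The question matters most for rational homology spheres, where the $L$-space conjecture \cite{BGW,Juh} predicts exactly when taut foliations exist. The proof that $L$-spaces have none \cite{OS} rests on the Eliashberg--Thurston theorem \cite{ET}, which assumes $C^2$ regularity. No smoothing theorem was available, and Bowden \cite{Bow} and Kazez--Roberts \cite{KR17} closed the gap by reproving that theorem for $C^0$-foliations. In this article we smooth the foliations themselves, to class $C^1$.

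\subsection{Earlier smoothing theorems}

Along the leaves there is no difficulty. Call a foliation \textbf{leafwise smooth} if it has charts which are smooth along the plaques, with all derivatives in those directions continuous.

\begin{thm}[Calegari \cite{Cal}, Kazez--Roberts \cite{KR19}]\label{thm:leafwise}
Every topological foliation of a closed $3$-manifold is isotopic to a leafwise smooth one. For a $C^0$-foliation transverse to a smooth flow, the isotopy can be chosen to preserve each orbit and to change the tangent plane field arbitrarily little.
\end{thm}

In the transverse direction, Deroin, Kleptsyn and Navas \cite{DKN} showed that a change of coordinates makes the holonomy Lipschitz. An isotopy cannot in general achieve $C^1$ holonomy, because of Thurston's stability theorem \cite{Thu}. Nor can one expect $C^2$ by other means: Brittenham, Naimi and Roberts \cite{BNR} found graph manifolds which have $C^0$-foliations without compact leaves, but no such $C^2$ foliations. When there is enough homology, Gabai's work answers the existence question.

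\begin{thm}[{Gabai \cite[Theorem 5.5]{Gab}}]\label{thm:gabai}
Let $M$ be closed, oriented and irreducible. If a nonzero class in $H_2(M)$ has a norm-minimizing representative without torus components, then $M$ carries a cooriented taut $C^\infty$ foliation.
\end{thm}

To our knowledge, Lipschitz holonomy was the best regularity known in general for rational homology spheres.

\subsection{Ribbons and drains}

Our starting point is the mechanism behind the Eliashberg--Thurston theorem with boundary of Massoni and Zung \cite[\S 9]{MZ}. They first install a few \emph{drains}, arranged so that every leaf reaches one. A modification made anywhere is then paid for by twisting the foliation along a \emph{ribbon}, a long thin strip transverse to the leaves, which carries the defect to a drain. Ribbons come from the work of Vogel \cite{Vog} and Bowden \cite{Bow}, and the propagation of contactness along leaves goes back to \cite{ET}.

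In \cite{MZ} a drain only has to absorb the defect up to an inequality, since the goal is a contact structure. We need an equality, and we need it in class $C^1$. The obvious way to get an equality is to send the defect down an infinite spiral, as in Mather's infinite product \cite{Mat}. This fails to be $C^1$, because shrinking a diffeomorphism does not bring its derivative closer to $1$. Our drain instead cuts the defect into two halves and returns them to two disjoint parts of itself. Each round halves the $C^1$ size of the defect. Spreading a diffeomorphism over many intervals to gain $C^1$ regularity is an idea of Tsuboi \cite{Tsu}, who uses the actions of Denjoy and Pixton \cite{Pix}. The bookkeeping resembles the Ponzi schemes of Block and Weinberger \cite{BW}.

\subsection{Notation}

\begin{itemize}
\item $M$ is a closed, connected, oriented smooth $3$-manifold with a Riemannian metric. Foliations have codimension one and are cooriented.
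\item $Z$ is a smooth vector field transverse to the foliation $\F$, and $\psi$ is its flow. \textbf{Vertical} means along the orbits of $Z$.
\item A \textbf{box} is an embedded compact set $\{\psi_{G(a,t)}(a)\mid a\in\Delta,\ t\in T\}$. Here $\Delta$ is a smooth disk transverse to $Z$, $T$ is an interval, $G$ is continuous and strictly increasing in $t$, and the graph $z=G(\cdot,t)$ is a plaque for each $t$. We call $\Delta$ the \textbf{base} and $t$ the \textbf{label}.
\item A \textbf{$C^{1+\kappa}$-foliation} is one whose tangent plane field is $C^1$ with $\kappa$-H\"older derivatives. Its holonomy maps are $C^{1+\kappa}$.
\item The \textbf{curvature} of a $1$-form $\alpha$ is $\alpha\wedge d\alpha$. Invariant transverse measures are nonzero by convention.
\end{itemize}

\subsection{Results}

\subsubsection{Approximating foliations}

\begin{thmintro}[$C^1$ approximation]\label{thm:A}
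Let $\F$ be a $C^0$-foliation on $M$ with no invariant transverse measure. Then every $C^0$-neighborhood of $T\F$ contains the tangent plane field of a taut $C^{1+\kappa}$-foliation, for some $\kappa>0$.
\end{thmintro}

The exponent $\kappa$ depends on the approximation. The new foliation is $C^\infty$ outside finitely many drains, which can be placed in any neighborhood of the minimal sets.

\subsubsection{Applications}

\begin{corintro}[Existence of $C^1$ taut foliations]\label{cor:B}
Suppose $M$ is irreducible and carries a cooriented taut topological foliation. Assume that $b_1(M)=0$, or that the Thurston norm of $M$ is not identically zero. Then $M$ carries a cooriented taut $C^{1+\kappa}$-foliation for some $\kappa>0$. In particular, this holds for every rational homology sphere and every atoroidal manifold as above.
\end{corintro}

Thus the $L$-space conjecture is the same statement for topological foliations and for $C^1$ foliations. The corollary applies, for instance, to the rational homology spheres foliated in \cite{LR14,BGH}, and to those obtained by filling an interior rational point of a ziggurat \cite[Theorem E]{MZ}.

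\begin{corintro}[Surface group actions]\label{cor:C}
Let $\Sigma$ be a closed oriented surface, and let $\rho:\pi_1\Sigma\to\mathrm{Homeo}^+(S^1)$ preserve no probability measure; for example, let $\rho$ have nonzero Euler number. Then $\rho$ is a uniform limit of actions by $C^1$ diffeomorphisms.
\end{corintro}

\subsection{Further directions}

\paragraph{Invariant measures.} Theorem~\ref{thm:A} says nothing about foliations with an invariant transverse measure. As a result, the existence part of Question~\ref{q:main} is left open here for one class of irreducible manifolds: the toroidal ones with $b_1>0$ and identically zero Thurston norm.

\paragraph{Higher regularity.} Our estimates give no control of second derivatives. We do not know whether a hyperbolic $3$-manifold with a taut foliation has a $C^2$ one.

\paragraph{Families.} Mann \cite{Man} asks how many components $\mathrm{Hom}(\pi_1\Sigma,\mathrm{Diff}^r(S^1))$ has. A parametric version of Theorem~\ref{thm:A} would allow one to compare the cases $r=0$ and $r=1$.

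\subsection{Organization of the article}

\begin{itemize}
\item Part~\ref{part:found} contains three independent tools: a reduction to Lipschitz plane fields, a source of spiraling leaves, and the doubling trick.
\item Part~\ref{part:main} constructs the drains and proves Theorem~\ref{thm:A}.
\item Part~\ref{part:app} derives the corollaries.
\end{itemize}

\part{Foundations}\label{part:found}

\section{Lipschitz plane fields}

We need a version of the theorem of Deroin--Kleptsyn--Navas which controls the plane field. The first step of the proof is their argument.

\begin{prop}\label{prop:lip}
Every $C^0$-foliation $\F$ is vertically isotopic to a leafwise smooth foliation whose tangent plane field is Lipschitz and arbitrarily close to $T\F$. A Lipschitz $1$-form $\alpha$ defining the new foliation satisfies $\alpha\wedge d\alpha=0$ almost everywhere.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:leafwise}, we may assume that $\F$ is leafwise smooth.
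\begin{itemize}[leftmargin=*]
\item \emph{Step 1: Lipschitz labels.} Cover $M$ by the interiors of finitely many boxes, each lying in the interior of a larger box. Let $T$ be the disjoint union of the label intervals of the larger boxes. By compactness, the changes of label between the smaller boxes are locally given by a finite set $\mathcal K$ of homeomorphisms between open intervals of $T$. Take $\mathcal K$ closed under inversion and put
\[
\nu=\sum_{m\ge0}(2|\mathcal K|)^{-m}\sum_{k_1,\dots,k_m\in\mathcal K}(k_1\cdots k_m)_*\mathrm{Leb},
\]
where each composition pushes forward Lebesgue measure on its domain. The measure $\nu$ is finite, has full support and has no atoms. It satisfies $k_*\nu\le2|\mathcal K|\,\nu$ for $k\in\mathcal K$. Reparametrize $T$ by $\nu$. All changes of label are now bi-Lipschitz.

\item \emph{Step 2: straightening.} Say that $\F$ is \emph{regular} at a point of a box if, near that point, $G$ and $\partial_aG$ are Lipschitz in $(a,t)$ and $G$ is bi-Lipschitz in $t$. Passing to another box changes $a$ smoothly, adds a smooth function of $a$ to $G$, and changes $t$ by a bi-Lipschitz map. So regularity does not depend on the box.

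In one box, subdivide the label interval finely. Let $\widetilde G$ agree with $G$ at the subdivision labels and be affine in $t$ between them. Then $\widetilde G$ is regular throughout the box. Let $\chi(a)$ be a cutoff function which vanishes near the boundary of the base and equals $1$ on a slightly smaller disk. Replace $G$ by
\[
(1-\chi)\,G+\chi\,\widetilde G .
\]
This function increases with $t$, and it equals $G$ on the top and bottom plaques and near the sides. It therefore defines a vertical isotopy, along which we carry all boxes and labels. Leafwise smoothness is preserved. Regular points stay regular, and the points inside the box over $\{\chi=1\}$ become regular. As the mesh tends to zero, the new function and its $a$-derivative converge uniformly to $G$ and $\partial_aG$.

We treat the boxes in turn, choosing the cutoffs so that the open parts over $\{\chi=1\}$ still cover $M$. The final foliation is regular everywhere. In a box, $t$ is then a Lipschitz function of $(a,z)$, and so is the slope $P(a,z)=\partial_aG(a,t)$.

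\item \emph{Step 3: curvature.} At a point where $P$ is differentiable, differentiating the identity $P_j(a,G(a,t))=\partial_jG(a,t)$ along the plaque gives $\partial_iP_j+P_i\,\partial_zP_j=\partial_i\partial_jG$. This is symmetric in $i$ and $j$, which says that the curvature vanishes there.\qedhere
\end{itemize}
\end{proof}

\begin{assum}\label{assum}
Until the end of Part~\ref{part:main}, $\F$ is leafwise smooth, is defined by a Lipschitz $1$-form $\alpha$, and has no invariant transverse measure. In particular, it has no compact leaf.
\end{assum}

\begin{rem}\label{rem:gronwall}
Suppose a sequence of plane fields converges uniformly to $T\F$. By Gr\"onwall's inequality, the lifts to these plane fields of a path in the base of a box converge uniformly to its lifts to $\F$. The same then holds for plaques and holonomy maps, wherever the plane fields are integrable.
\end{rem}

\section{Spirals in minimal sets}

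The next lemma is a form of a theorem of Sacksteder \cite{Sac}. We include a proof because we need the spiraling leaves to lie in the minimal set itself.

\begin{lem}\label{lem:spiral}
Every minimal set $\Lambda$ contains a smooth embedded oriented loop $\gamma$, lying in a leaf, with the following property. There is a vertical segment $[0,\delta]$ with $0\in\gamma$ on which the holonomy $h$ of $\gamma$ satisfies $h(t)<t$ for $t>0$, and points of $\Lambda\cap(0,\delta)$ accumulate at $0$.
\end{lem}

\begin{proof}
The leaves are noncompact, so some embedded closed transversal $C$ meets $\Lambda$. The set $K=C\cap\Lambda$ has no isolated point, and each leaf of $\Lambda$ meets $K$ in a dense set. By a \emph{holonomy map} we mean a homeomorphism between arcs of $C$ which, near each point, is the holonomy of a leafwise path. For a closed arc $I$ whose interior meets $K$, a \emph{translate} of $I$ is its image under a holonomy map. Let $N_I(A)$ be the supremum of the numbers of pairwise disjoint translates of $I$ inside a set $A\subset C$.

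\begin{itemize}[leftmargin=*]
\item \emph{Step 1: $N_I(C)=\infty$ for some $I$.} Suppose not, and let $I$ shrink to a point $x\in K\cap\inte I$. The leaf of $x$ meets $C$ infinitely often, so $N_I(C)\to\infty$. Choose a disjoint family of $N_I(C)$ translates, and let $m_I$ be the uniform probability measure on the corresponding images of $x$.

Let $A$ be a closed arc. At most $N_I(A)$ members of the family lie in $A$. At least $N_I(A)$ members meet $A$, since otherwise we could exchange them and enlarge the family. At most two members meet $A$ without lying in it. Hence
\[
\big|N_I(C)\,m_I(A)-N_I(A)\big|\le2 .
\]
If a holonomy map $k$ is defined on $A$, then $N_I(kA)=N_I(A)$, so $|m_I(kA)-m_I(A)|\le4/N_I(C)$. A weak limit of the $m_I$ is thus a holonomy-invariant probability measure on $K$. It extends to an invariant transverse measure supported on $\Lambda$, which is a contradiction.

\item \emph{Step 2: a loop with nontrivial holonomy on $\Lambda$.} Fix $I$ as in Step 1, and distinct points $x,x'\in K\cap\inte I$. There are translates of $I$ shrinking to a point of $K$. Holonomy moves that point arbitrarily close to $x'$. So some holonomy map $k$ sends $I$ into $\inte I\setminus\{x\}$. The points $k^m(x)\in K$ are not fixed by $k$, and they converge monotonically to a fixed point $p\in K$.

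Therefore some loop in the leaf of $p$ has a holonomy germ which is not the identity on $\Lambda$. The loops whose germs are the identity on $\Lambda$ form a normal subgroup, and the fundamental group of a surface is normally generated by embedded loops. So some embedded loop also has a germ which is not the identity on $\Lambda$.

\item \emph{Step 3: the spiral.} Take a point $x\in\Lambda$, close to this loop on a vertical segment, which the holonomy moves. Orient the loop so that $x$ moves toward it. The iterates of $x$ converge monotonically to a fixed point in $\Lambda$, and there is no fixed point in between. Let $\gamma$ be the parallel loop through the limit point.\qedhere
\end{itemize}
\end{proof}

\section{The doubling trick}

A diffeomorphism supported in a subinterval is always extended by the identity.

\begin{lem}[Doubling trick]\label{lem:doubling}
Let $D$ be a compact interval, and let $g_1,g_2:D\to\inte D$ be smooth orientation-preserving embeddings. Let $I\subset\inte D$ be a compact interval such that $I$, $g_1(D)$ and $g_2(D)$ are pairwise disjoint. For every smooth diffeomorphism $f$ supported in $\inte I$, there are $\kappa>0$ and $C^{1+\kappa}$ diffeomorphisms $t_1,t_2$, supported in $\inte D$, such that
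\begin{equation}\label{eq:doubling}
t_2\,t_1=f\cdot(g_1t_1g_1^{-1})\cdot(g_2t_2g_2^{-1}).
\end{equation}
The same holds with $t_1t_2$ on the left.
\end{lem}

\begin{proof}
The three factors on the right commute, so the last sentence follows by exchanging the indices.
\begin{itemize}[leftmargin=*]
\item \emph{Step 1: the solution.} Put $f_s=(1-s)\,\id+sf$. For $J=[a,b]\subset[0,1]$, put $f_J=f_bf_a^{-1}$. Then $\|f_J-\id\|_{C^2}\le C|J|$. If $J^1$ and $J^2$ are the left and right halves of $J$, then $f_J=f_{J^2}f_{J^1}$.

For a word $\omega=i_1\cdots i_m$ in $\{1,2\}$, put $g_\omega=g_{i_m}\circ\dots\circ g_{i_1}$. Define $J_\varnothing=[0,1]$ and $J_{\omega i}=(J_\omega)^i$. The intervals $g_\omega(I)$ are pairwise disjoint, as one sees by comparing last letters. Define
\[
t_i=g_\omega\,f_{J_{\omega i}}\,g_\omega^{-1}\quad\text{on }g_\omega(I),
\]
and $t_i=\id$ elsewhere. On $g_\omega(I)$, both sides of \eqref{eq:doubling} equal $g_\omega f_{J_\omega}g_\omega^{-1}$. Elsewhere both are the identity.

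\item \emph{Step 2: distortion.} Let $L$ bound $|(\log g_1')'|$ and $|(\log g_2')'|$, and let $\omega_j$ be the prefix of $\omega$ of length $j$. Disjointness gives $\sum_j|g_{\omega_j}(I)|\le|D|$. By the chain rule, $\log g_\omega'$ varies by at most $L|D|$ on $I$, for every word. Hence $g_{\omega_j}'\le e^{L|D|}\,|g_{\omega_j}(I)|/|I|$ on $I$. Applying the chain rule again,
\[
|(\log g_\omega')'|\le L\sum_jg_{\omega_j}'\le Le^{L|D|}\,|D|/|I|\qquad\text{on }I.
\]
This bound does not depend on $\omega$.

\item \emph{Step 3: regularity.} Let $\omega$ have length $m$, and write $J=J_{\omega i}$. For $x\in I$,
\[
\log t_i'(g_\omega x)=\log f_J'(x)+\log g_\omega'(f_Jx)-\log g_\omega'(x)=O(2^{-m}).
\]
Write $t_i=\id+\sum_m\phi_m$, where $\phi_m$ is supported in the intervals $g_\omega(I)$ with $\omega$ of length $m$. Each $\phi_m$ is smooth, and $\|\phi_m'\|_\infty\le C2^{-m}$. The first two derivatives of $g_\omega^{\pm1}$ grow at most exponentially in $m$, so $\|\phi_m''\|_\infty\le CB^m$ for some $B$. The $\kappa$-H\"older seminorm of $\phi_m'$ is therefore at most $C\,2^{-m(1-\kappa)}B^{m\kappa}$. For small $\kappa$, the series converges in $C^{1+\kappa}$. At each point at most one $\phi_m'$ is nonzero, so $t_i'>0$.\qedhere
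\end{itemize}
\end{proof}

\part{From continuous to differentiable foliations}\label{part:main}

The proof of Theorem~\ref{thm:A} has three steps.
\begin{itemize}[leftmargin=*]
\item \textbf{Step 1.} We build a drain at each minimal set, with a small open \emph{entrance}. Every leaf passes through an entrance.
\item \textbf{Step 2.} We mollify $\alpha$, which creates a little curvature everywhere. We sweep that curvature along ribbons into the entrances. What remains is a smooth foliation outside the entrances.
\item \textbf{Step 3.} The curvature in an entrance appears as nontrivial holonomy around it. We cancel this holonomy by twisting inside the drain, as prescribed by the doubling trick, and then fill in the foliation.
\end{itemize}

\section{Drains and their entrances}\label{sec:drains}

\begin{defn}\label{def:drain}
A \textbf{drain} for a minimal set $\Lambda$ consists of three boxes for $\F$.
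\begin{itemize}
\item The \textbf{hub} has a round disk $\Delta$ as its base. Its plaques are labeled by a vertical segment over the center of $\Delta$, which contains an interval $[0,\delta]$ in its interior.
\item Two \textbf{ribbons} $R_h$ and $R_g$ have rectangular bases. Each has an \emph{outgoing} and an \emph{incoming} end, attached to the vertical boundary of the hub. The four ends lie over disjoint arcs of $\partial\Delta$, and the three boxes are otherwise disjoint.
\end{itemize}
Following the plaques of the ribbons from the outgoing to the incoming end gives maps of labels
\[
h:[0,\delta]\to[0,\delta),\qquad g:[0,\eta]\to(0,\delta).
\]
We require that $h(0)=0$, that $h(t)<t$ for $t>0$, and that the plaques labeled $0$ and $g(0)$ lie in $\Lambda$.
\end{defn}

This is an embedded form of the classical picture of a resilient leaf: $R_h$ spirals onto a loop, and $R_g$ leads from that loop back into the spiral. Labels increase toward the spiraling side. If necessary, we replace $Z$ by $-Z$ in the description of a drain.

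\begin{prop}\label{prop:drains}
There are finitely many minimal sets. Each has a drain inside any given neighborhood of it.
\end{prop}

\begin{proof}
Let $\gamma$ and $h$ be given by Lemma~\ref{lem:spiral}, and let $L\subset\Lambda$ be the leaf of $\gamma$. Work in a thin vertical annulus through $\gamma$. Let $\mathbb A$ be the union of the leaf segments which start on $[0,\delta]$ and go once around this annulus. The set $\mathbb A$ is compact, and a leaf followed forward around the annulus never leaves it. We take $\delta$ small, and strictly smaller than the number provided by the lemma.

Since $L$ is dense in $\Lambda$, it meets $\mathbb A\setminus\gamma$. Choose an embedded path in $L$ from $\gamma$ to $\mathbb A\setminus\gamma$, transverse to the annulus. It meets $\mathbb A$ in finitely many points. Keep the part $\sigma$ between its first point in $\mathbb A\setminus\gamma$ and its last previous point on $\gamma$. Then $\sigma$ meets $\mathbb A$ only at its endpoints. This remains true if we increase $\delta$ slightly. We do so, to make the final point of $\sigma$ interior to the vertical segment $T$ of $\mathbb A$ which contains it. By modifying $\sigma$ in a thin collar of $\gamma$ in $L$, we arrange that it starts at the foot of $T$. Finally, we perturb $\sigma$ so that its two ends project to different directions at $T$.

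Rename $T$ as $[0,\delta]$. The leaf segments which start on $T$ and go once around $\mathbb A$ form a vertical strip, whose holonomy we again call $h$. For small $\eta$, the leafwise lifts of $\sigma$ starting on $[0,\eta]$ form a second embedded vertical strip, with holonomy $g:[0,\eta]\to(0,\delta)$. It meets $\mathbb A$ only at its ends. Thicken $T$ slightly to a hub, and the two strips to ribbons. This is a drain. It lies as close to $\gamma\cup\sigma\subset\Lambda$ as we like, if $\delta$, $\eta$ and the thickening are small.

Let $W_\Lambda$ be the union of the leaves which meet $(0,\delta)$. It is an open set containing $\Lambda$. Each of its leaves accumulates on $\gamma$, so it meets no other minimal set. Every leaf accumulates on some minimal set, so the sets $W_\Lambda$ cover $M$. By compactness, there are only finitely many minimal sets.
\end{proof}

We now fix pairwise disjoint drains, one for each minimal set. In each, we also fix the following data.
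\begin{itemize}
\item Concentric disks $\Delta'\Subset\Delta''\Subset\Delta$. We call $\Delta\setminus\inte\Delta''$ the \textbf{collar}, and we prolong the four ends of the ribbons across it through disjoint sectors.
\item A smooth function $\chi$ with values in $[0,1]$ on the base of each prolonged ribbon, equal to $0$ near its left side and to $1$ near its right side.
\item A smooth function $\vartheta:\Delta\to[0,1]$, equal to $0$ near $\Delta''$ and to $1$ near $\partial\Delta$.
\end{itemize}

\paragraph{Entrances.} Let $\varrho>0$. In each drain, choose a closed interval $D\subset(0,\delta)$ with $g(0)\in\inte D$, so short that the intervals
\[
D_k=h^k(D),\qquad k\ge0,
\]
are pairwise disjoint and have length less than $\varrho$. This is possible because $h^k(\delta)\to0$. Choose $n\ge1$ such that $D_k\subset(0,\eta)$ and $g(D_k)\subset\inte D$ for $k\ge n$. Put
\begin{equation}\label{eq:g12}
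g_1=gh^n,\qquad g_2=gh^{n+1},\qquad I=gh^{n+2}(D).
\end{equation}
Then $I$, $g_1(D)$ and $g_2(D)$ are pairwise disjoint and lie in $\inte D$. The interior of $I$ meets $\Lambda$. Choose an open interval $I'\Subset\inte I$ which meets $\Lambda$. The \textbf{entrance} of the drain is the open part of the hub over $\inte\Delta'$ with labels in $I'$.

Let $E$ be the union of the entrances. It is open and meets every minimal set, so \emph{every leaf meets $E$}. The entrances depend on $\varrho$, but the drains and their cutoff functions do not.

\section{Sweeping curvature along ribbons}

\subsection{Admissible families}

We consider families indexed by small $\eps>0$. Let $\Sy$ be the class of families of smooth functions $u_\eps$ such that
\[
|\nabla^ku_\eps|\le C_k\,\eps^{-k}\qquad\text{for all }k\ge0,
\]
with constants independent of $\eps$. This class is closed under sums and products, under inverses of functions bounded away from zero, and under integration in one variable over a bounded interval. It is also closed under composition with maps whose first derivatives lie in $\Sy$. A family which is $O(\eps)$ and has first derivatives in $\Sy$ belongs to $\eps\Sy$. We apply this notation to forms through their coefficients.

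\begin{defn}
A family of smooth $1$-forms $\alpha_\eps$ is \textbf{admissible} if $\alpha_\eps\to\alpha$ uniformly, the first derivatives of $\alpha_\eps$ lie in $\Sy$, and $\alpha_\eps\wedge d\alpha_\eps\in\eps\Sy$.
\end{defn}

\begin{lem}\label{lem:mollify}
Admissible families exist.
\end{lem}

\begin{proof}
Let $(\lambda_i)$ be a partition of unity subordinate to finitely many charts. Let $\alpha^i_\eps$ be the convolution of $\alpha$, in the $i$th chart, with a standard mollifier $k_\eps$. Put $\alpha_\eps=\sum\lambda_i\alpha^i_\eps$. Since $\alpha$ is Lipschitz, $\alpha^i_\eps-\alpha=O(\eps)$ and the first derivatives of $\alpha_\eps^i$ lie in $\Sy$. Using $\sum d\lambda_i=0$, we get
\[
\alpha_\eps\wedge d\alpha_\eps=\sum_i\lambda_i\,\alpha_\eps\wedge d\alpha^i_\eps+\sum_i\alpha_\eps\wedge d\lambda_i\wedge(\alpha^i_\eps-\alpha_\eps).
\]
The second sum lies in $\eps\Sy$. Since $\alpha\wedge d\alpha=0$ almost everywhere, in the $i$th chart we have
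\[
(\alpha_\eps\wedge d\alpha^i_\eps)(q)=\int k_\eps(q-q')\,\big(\alpha_\eps(q)-\alpha(q')\big)\wedge d\alpha(q')\,dq' .
\]
The difference in parentheses is $O(\eps)$ on the support of the kernel, and $d\alpha$ is bounded. Each derivative in $q$ costs at most a factor $\eps^{-1}$. So the first sum lies in $\eps\Sy$ as well.
\end{proof}

\subsection{Adapted coordinates}\label{sec:coords}

Let $\alpha_\eps$ be admissible. In a chart where $\partial_z$ is vertical, write $\ker\alpha_\eps=\ker(dz-P_1\,dx-P_2\,dy)$. Let $w$ be a first integral of the vector field $\partial_y+P_2\,\partial_z$. We assume that its restriction to $\{y=0\}$ has first derivatives in $\Sy$, and that $\partial_zw$ is bounded away from zero there.

The orbits of this vector field are graphs $z=\Phi(x,y,w)$, where $\partial_y\Phi=P_2(x,y,\Phi)$. Differentiate this equation $k\ge1$ times. By induction on $k$, the $k$th derivatives of $\Phi$ satisfy linear equations with bounded coefficients and source terms $O(\eps^{1-k})$. By Gr\"onwall's inequality, the first derivatives of $\Phi$ lie in $\Sy$, and $\partial_w\Phi$ is bounded away from zero. So the class $\Sy$ is the same in the coordinates $(x,y,z)$ and $(x,y,w)$. In the latter,
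\begin{equation}\label{eq:curv}
\alpha_\eps=\mu\,(dw-p\,dx),\qquad \alpha_\eps\wedge d\alpha_\eps=\mu^2\,\partial_yp\ dx\wedge dy\wedge dw,
\end{equation}
where $\mu^{\pm1}\in\Sy$. In particular, $\partial_yp\in\eps\Sy$.

\subsection{Sweeping}

\begin{prop}[Sweeping]\label{prop:sweep}
There is an admissible family whose curvature vanishes on $M\setminus E$.
\end{prop}

\begin{proof}
Let $q\in M\setminus E$. Join $q$ to $E$ by a smooth embedded arc in its leaf. Around this arc, choose coordinates
\[
(x,y,z)\in[-1,1]\times[-1,2]\times[-1,1]
\]
such that $q$ is the origin, $\{z=0\}$ is a plaque, $\partial_z$ is vertical, and $\{y\ge1\}\subset E$. This chart is the ribbon along which we sweep.

Let $\alpha_\eps$ be any admissible family. Take $w$ as in Section~\ref{sec:coords}, with $w=z$ on $\{y=0\}$. By Remark~\ref{rem:gronwall}, there is $r>0$, depending only on $\F$ and the chart, such that the coordinates $(x,y,w)$ are defined along the whole chart for $|w|\le r$ and small $\eps$. Choose three cutoff functions:
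\begin{itemize}
\item $\zeta(x,w)$ has compact support in $\{|x|<1,\ |w|<r\}$, and equals $1$ near $(0,0)$;
\item $\tau_0(y)$ vanishes near $y=-1$, and equals $1$ for $y\ge-1/2$;
\item $\tau_1(y)$ equals $1$ for $y\le1$, and vanishes near $y=2$.
\end{itemize}
Define
\[
\widetilde p=p-\zeta\,\tau_1\int_{-1}^y\tau_0\,\partial_yp\ dy',\qquad \widetilde\alpha_\eps=\mu\,(dw-\widetilde p\,dx).
\]
The difference $\widetilde p-p$ has compact support in the interior of the chart. It lies in $\eps\Sy$, and so does its $y$-derivative. By \eqref{eq:curv}, the family $\widetilde\alpha_\eps$ is admissible. For $y\le1$,
\begin{equation}\label{eq:kill}
\partial_y\widetilde p=(1-\zeta\tau_0)\,\partial_yp .
\end{equation}
Two things follow. First, at any point of $M\setminus E$ where the curvature vanished, it still vanishes. Second, for small $\eps$ the new curvature vanishes on a neighborhood $V_q$ of $q$. Since $w$ converges to the corresponding first integral for $\F$, we can choose $V_q$ independently of the family.

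Finitely many of the $V_q$ cover the compact set $M\setminus E$. Start with the family of Lemma~\ref{lem:mollify}, and apply the corresponding operations one after another.
\end{proof}

\begin{rem}
The sweeping ribbons may cross each other and the drains. This does no harm, because \eqref{eq:kill} never creates curvature outside $E$.
\end{rem}

\section{Emptying the drains}

Let $\alpha_\eps$ be given by Proposition~\ref{prop:sweep}, and put $\xi_\eps=\ker\alpha_\eps$.

\begin{prop}\label{prop:absorb}
There is a constant $C$, depending only on $\F$ and on the drains with their cutoff functions, with the following property. For every $\varrho>0$ and all sufficiently small $\eps$, the plane field $\xi_\eps$ can be modified inside the drains to become the tangent plane field of a $C^{1+\kappa}$-foliation, for some $\kappa>0$, at distance at most $C\varrho$ from $T\F$.
\end{prop}

\begin{proof}
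We treat each drain separately. The plane field $\xi_\eps$ is integrable on the ribbons and over the collar. We will only use labels in compact subsets of the interiors of the label intervals. For small $\eps$, the corresponding plaques of $\xi_\eps$ stay in the boxes of the drain and are close to those of $\F$.

\begin{itemize}[leftmargin=*]
\item \emph{Step 1: the defect.} Let $(x,y)$ be coordinates on $\Delta$ centered at $0$. Define a function $w$ on the hub as follows. It equals the label on the central vertical segment. It is constant along the lifts to $\xi_\eps$ of the $x$-axis, and then along the lifts of the lines $\{x=\mathrm{const}\}$. The discussion of Section~\ref{sec:coords} applies to each of these two extensions. In \eqref{eq:curv} we have $p=0$ on $\{y=0\}$, so $p=O(\eps)$. Hence the level sets $\{w=t\}$ are smooth graphs $z=G_0(a,t)$ over $\Delta$, whose tangent planes are $O(\eps)$-close to $\xi_\eps$.

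For small $\eps$, the values of $w$ on the entrance lie in a compact subset of $\inte I$. For all other values, $p$ vanishes identically and the level sets are plaques of $\xi_\eps$. So the holonomy $f$ of $\xi_\eps$ around the collar is a smooth diffeomorphism supported in $\inte I$. We travel around the collar in the direction which crosses outgoing ends from left to right. Since the leaves are oriented, we then cross incoming ends from right to left.

Cut the collar along a radial arc away from the ribbons. Label the plaques of $\xi_\eps$ over the resulting disk by the value of $w$ at its initial edge. From now on, $h$ and $g$ denote the holonomies of $\xi_\eps$ along the ribbons in these labels. They are smooth, and uniformly close to the original maps. Keeping $D$, $n$ and $I$, we redefine $D_1,\dots,D_{n+1}$, $g_1$ and $g_2$ using these new maps. For small $\eps$, the intervals $D_0,\dots,D_{n+1}$ are still disjoint and shorter than $\varrho$. Likewise $I$, $g_1(D)$ and $g_2(D)$ are still pairwise disjoint in $\inte D$.

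\item \emph{Step 2: twisting along the ribbons.} Let $z=G(a,t)$ be the plaques of $\xi_\eps$ on a prolonged ribbon, labeled at the outgoing end. Let $u$ be a diffeomorphism supported in the interior of the label interval. To \emph{twist by $u$} is to replace these plaques by
\begin{equation}\label{eq:twist}
z=\big(1-\chi(a)\big)\,G(a,t)+\chi(a)\,G(a,u(t)).
\end{equation}
The right side increases with $t$, so this is a foliation. It agrees with the old one near the top, the bottom and the two sides of the ribbon. A leaf which crosses the ribbon from left to right has its label changed from $t$ to $u(t)$.

Twist $R_h$ by $u$ and $R_g$ by $v$. The holonomy around the collar becomes the product of the five maps
\begin{equation}\label{eq:five}
f,\qquad u,\qquad (huh^{-1})^{-1},\qquad v,\qquad (gvg^{-1})^{-1},
\end{equation}
in the order in which we meet the cut and the four ends.

\item \emph{Step 3: cancelling the holonomy.} Apply Lemma~\ref{lem:doubling} to $f^{-1}$. The order of $t_1$ and $t_2$ will be chosen in a moment. Put
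\[
S=(g_1t_1g_1^{-1})(g_2t_2g_2^{-1}),\qquad U=f^{-1}S,
\]
so that $U$ is the product of $t_1$ and $t_2$ in that order. For $\varphi$ supported in $D$, write $\varphi^{[k]}=h^k\varphi h^{-k}$, which is supported in $D_k$. Define
\[
u=U^{[0]}\cdots U^{[n-1]}\,t_2^{[n]},\qquad v=t_1^{[n]}\,t_2^{[n+1]} .
\]
By \eqref{eq:g12}, we have $gvg^{-1}=S$. The five maps \eqref{eq:five} preserve each $D_k$ and are the identity outside $D_0\cup\dots\cup D_{n+1}$. Their restrictions are as follows.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|ccccc}
 & f & u & huh^{-1} & v & gvg^{-1}\\ \hline
D_0 & f & U & \id & \id & S\\
D_k,\ 0<k<n & \id & U^{[k]} & U^{[k]} & \id & \id\\
D_n & \id & t_2^{[n]} & U^{[n]} & t_1^{[n]} & \id\\
D_{n+1} & \id & \id & t_2^{[n+1]} & t_2^{[n+1]} & \id
\end{array}
\]
On $D_0$ the product is trivial in either cyclic order, because $f$ and $S$ have disjoint supports and $U=f^{-1}S$. In the second and fourth rows, two mutually inverse maps cancel. On $D_n$ the product is trivial exactly when $U=t_2t_1$, or exactly when $U=t_1t_2$, according to the cyclic order of the ends. We choose the version of Lemma~\ref{lem:doubling} which matches. The holonomy around the collar is then trivial.

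\item \emph{Step 4: filling the hub.} The leaves of the twisted foliation over the collar are now graphs $z=G_1(a,t)$, which we label by the value of $w$ over a base point. For $t$ outside the intervals $D_k$, we have $G_1=G_0$. Replace the plane field in the hub by the tangent planes of the graphs
\begin{equation}\label{eq:fill}
z=\big(1-\vartheta(a)\big)\,G_0(a,t)+\vartheta(a)\,G_1(a,t),\qquad a\in\Delta .
\end{equation}
These graphs form a foliation, which matches the twisted one near the boundary of the hub. After doing this in every drain, we have a foliation of $M$.

In \eqref{eq:twist} and \eqref{eq:fill}, the graphing functions and their $a$-derivatives are $C^{1+\kappa}$ in $(a,t)$, and the $t$-derivatives of the graphing functions are positive. By the inverse function theorem, $t$ is a $C^{1+\kappa}$ function of $(a,z)$. So the tangent plane field is $C^{1+\kappa}$. Outside the drains it equals $\xi_\eps$.

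\item \emph{Step 5: size of the modification.} Each of \eqref{eq:twist} and \eqref{eq:fill} interpolates between two graphs which either coincide, or have labels in one interval $D_k$ of length less than $\varrho$. Since $T\F$ is Lipschitz, Remark~\ref{rem:gronwall} shows that the vertical distance between the two graphs is at most $C\varrho+o(1)$ as $\eps\to0$. The slope of the interpolation is a convex combination of their slopes, plus their difference multiplied by $d\chi$ or $d\vartheta$. The graphs $G$ and $G_0$ have slopes within $o(1)$ of $T\F$. We deduce that \eqref{eq:twist}, hence $G_1$, and then \eqref{eq:fill} have slopes within $C\varrho+o(1)$ of $T\F$. The constants involve only $\F$, the drains and the cutoff functions, all of which were fixed before $\varrho$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Proposition~\ref{prop:lip}, we may work under Standing Assumption~\ref{assum}. Choose the drains, then a small $\varrho$, then the entrances, then the family of Proposition~\ref{prop:sweep}, and finally a small $\eps$. Proposition~\ref{prop:absorb} gives $C^{1+\kappa}$-foliations whose tangent plane fields are as close to $T\F$ as we wish.

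It remains to check tautness. Every leaf of $\F$ is noncompact, and so meets a smooth closed transversal. By compactness, there are finitely many such transversals with the property that every point is joined to one of them by a leafwise path of uniformly bounded length. By Remark~\ref{rem:gronwall}, every foliation whose plane field is close enough to $T\F$ has the same property.
\end{proof}

\part{Applications}\label{part:app}

\section{Existence of differentiable taut foliations}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
Suppose that $b_1(M)=0$. By Theorem~\ref{thm:leafwise}, we may take the taut foliation to be a $C^0$-foliation. An invariant transverse measure would define a class in $H^1(M;\R)$, and this class would be positive on a closed transversal through the support of the measure. So there is no such measure, and Theorem~\ref{thm:A} applies.

Suppose next that the Thurston norm is not identically zero. Then some norm-minimizing surface has a component of genus at least two. That component is norm-minimizing in its own class, which is therefore nonzero. Theorem~\ref{thm:gabai} applies.

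Finally, an irreducible manifold with $b_1>0$ and identically zero Thurston norm contains an incompressible torus. So every atoroidal manifold falls under one of the two cases.
\end{proof}

\section{Actions on the circle}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
The suspension of $\rho$ is a foliation of a circle bundle over $\Sigma$. Let $Z$ be a smooth vector field tangent to the fibers. After an isotopy along the fibers, the suspension is a $C^0$-foliation transverse to $Z$ \cite[Lemma 6.1]{MZ}. It has no invariant transverse measure, since $\rho$ preserves no probability measure.

The isotopy of Proposition~\ref{prop:lip} is also along the fibers. So the resulting Lipschitz plane field has holonomy $k\rho k^{-1}$, for some circle homeomorphism $k$. The foliations of Theorem~\ref{thm:A} which approximate it are transverse to the fibers. Their holonomy representations $\rho_m$ take values in $\mathrm{Diff}^1_+(S^1)$, and $\rho_m\to k\rho k^{-1}$ by Remark~\ref{rem:gronwall}. Choose smooth diffeomorphisms $k_j\to k$. If $m(j)$ grows fast enough, the $C^1$ actions $k_j^{-1}\rho_{m(j)}k_j$ converge uniformly to $\rho$.
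\end{proof}

\end{document}
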